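\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{maindefn}{Definition}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\rp}{{\mathbb{RP}}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\Nh}{\widehat{N}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\sign{sign}

\begin{document}

\title{Alternating knots and ribbon rational balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greene and Owens conjectured that a cubiquitous embedding between the chessboard lattices of two alternating links guarantees a ribbon rational homology cobordism between their double branched covers. We show that this is false. We construct infinitely many alternating knots whose double branched covers bound smooth rational homology balls, but bound none without three-handles.
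\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A \emph{rational ball} is a compact oriented four-manifold with the rational homology of $D^4$. The double cover of $D^4$ branched along a slice disk is an example. More generally, if a link $L$ with nonzero determinant bounds a surface in $D^4$ with Euler characteristic one and no closed components, then its double branched cover $\Sigma(L)$ bounds a rational ball \cite[Proposition 2.6]{do}. When the surface is ribbon, the ball has the first of the following two properties.

\begin{maindefn}
A smooth rational ball is \emph{ribbon} if it has a handle decomposition with no handles of index greater than two. A topological rational ball $W$ is \emph{homotopy ribbon} if $\pi_1(\partial W)\to\pi_1(W)$ is surjective.
\end{maindefn}

Turning the handles upside down shows that ribbon balls are homotopy ribbon. Similarly, a \emph{ribbon cobordism} from $Y_1$ to $Y_2$ is a rational homology cobordism built from $Y_1\times[0,1]$ with one- and two-handles \cite{dlvw}. A ribbon cobordism from $S^3$ is a punctured ribbon ball.

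For a nonsplit alternating link $L$, let $\Lambda(L)$ be the lattice of integer flows on the black Tait graph of a reduced alternating diagram. A sublattice of $\Lambda\oplus\zz^m$ is \emph{cubiquitous} if it meets every cube $x+\{0,1\}^m$ with $x\in\Lambda\oplus\zz^m$. If $\Sigma(L)$ bounds a smooth rational ball, then $\Lambda(L)$ has a cubiquitous embedding in some $\zz^m$ \cite{gj}, \cite[Theorem 1]{go}. Greene and Owens proved that a ribbon cobordism from $\Sigma(L_1)$ to $\Sigma(L_2)$ gives a cubiquitous embedding of $\Lambda(L_2)$ in some $\Lambda(L_1)\oplus\zz^m$, and they proposed the converse.

\begin{conjecture}[{\cite[Conjecture 6]{go}}]
Let $L_1$ and $L_2$ be nonsplit alternating links. If $\Lambda(L_2)$ has a cubiquitous embedding in $\Lambda(L_1)\oplus\zz^m$ for some $m$, then there is a ribbon cobordism from $\Sigma(L_1)$ to $\Sigma(L_2)$.
\end{conjecture}

We show that this fails already when $L_1$ is the unknot, and that it fails for a topological reason.

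\begin{maintheorem}
\label{thm:main}
There are infinitely many alternating knots $K$ with the following properties.
\begin{enumerate}
\item $\Sigma(K)$ bounds a smooth rational ball.
\item $\Sigma(K)\#\rp^3\#\rp^3$ bounds a ribbon rational ball.
\item $\Sigma(K)$ does not bound a homotopy ribbon rational ball.
\end{enumerate}
\end{maintheorem}

The lattice of the unknot is zero, so parts (1) and (3), together with \cite[Theorem 1]{go}, have the following consequence.

\begin{maincor}
For each knot $K$ in Theorem \ref{thm:main}, the lattice $\Lambda(K)$ has a cubiquitous embedding in some $\zz^m$, but there is no ribbon cobordism from $S^3$ to $\Sigma(K)$. Thus Conjecture 6 of \cite{go} is false.
\end{maincor}

Since $\rp^3\#\rp^3$ itself bounds a ribbon ball, part (2) shows that cancellation fails for bounding a ribbon ball, even among double covers of alternating links. The weaker Conjecture 2 of \cite{go}, which asks only for some rational ball, holds for our examples and is not decided here.

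Our knots are invariant under $x\mapsto-x$, so $\Sigma(K)$ has an orientation-reversing involution. This gives parts (1) and (2). The involution also lets us compute the image of $[\Sigma(K)]$ in the third homology of the binary tetrahedral group, for certain representations, and the image is often nonzero (Section \ref{sec:inv}). We build $K$ from an arrangement of seven great circles (Section \ref{sec:circles}) by inserting two trefoils and many long twists (Section \ref{sec:twists}). The twists restrict which representations can extend over a homotopy ribbon ball. Duality forces many representations to extend, and in Section \ref{sec:proof} we find that one of them must have nonzero homology class, which is impossible.

\medskip
\noindent{\bf Related work.}
With $L_1$ the unknot, the conjecture holds when $L_2$ is a two-bridge link, by Lisca's theorem \cite{lisca}, and when $L_2$ has normalised determinant one \cite[Theorem 3]{go}. See \cite{csssz} for further results on cubiquity. Brejevs \cite{brejevs} found alternating knots that are not slice although their double branched covers bound rational balls. Those obstructions concern disks in $D^4$, and do not rule out ribbon balls.

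The construction of rational balls from orientation-reversing involutions is known; versions appear in work of Kawauchi \cite{kawauchi} and Simone \cite{simone}. Our use of signature defects follows Casson and Gordon \cite{cg}, and counting the characters that extend over a four-manifold goes back to Gilmer \cite{gilmer}. Aceto, Golla and Lecuona \cite{agl} used these signatures to bound the number of one-handles in a rational ball. Park and Powell \cite{pp} used the image of a fundamental class in the third homology of a metabelian group as an obstruction to a knot being homotopy ribbon.

\section{An obstruction using orientation-reversing involutions}
\label{sec:inv}

In this section $Y$ is a rational homology sphere, and $\phi$ is a smooth orientation-reversing involution of $Y$ with exactly two fixed points $p$ and $p'$. Let $Y^\circ$ be the complement of invariant open balls about these points, and let $N=Y^\circ/\phi$. This is a nonorientable manifold whose boundary is two projective planes. Gluing them together gives a closed manifold $\Nh$, with orientation cover $Y\#(S^1\times S^2)$.

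Write $\pi=\pi_1(Y,p)$. Choose a path $\beta$ from $p$ to $p'$ and put $\delta=\beta\cdot\overline{\phi\beta}\in\pi$. Then $\pi_1(N)=\pi\rtimes\langle c\rangle$, where $c$ has order two and acts by $\phi_*$. The groups of the two boundary components are generated by $c$ and $\delta c$, so
$$\pi_1(\Nh)=\langle\,\pi_1(N),\,s\mid scs^{-1}=\delta c\,\rangle.$$

\begin{lemma}
\label{lem:ball}
$Y\#\rp^3\#\rp^3$ bounds a ribbon rational ball $T$ that is homotopy equivalent to $N$. Moreover $Y$ bounds a smooth rational ball.
\end{lemma}
\begin{proof}
Let $T=(Y^\circ\times[-1,1])/(\phi\times-1)$, an orientable interval bundle over $N$. Its boundary consists of $Y^\circ$ and two punctured copies of $\rp^3$. The rational homology of $N$ is the $\phi$-invariant part of that of $Y^\circ$, which is the homology of a point because $\phi$ reverses the boundary spheres. As $N$ has boundary, it has a handle decomposition without three-handles, and this thickens to one for $T$.

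Attaching a three-handle to $T$ gives a rational homology cobordism between $Y$ and $\rp^3\#\rp^3$. Cap off the latter with the product of a punctured $\rp^3$ and an interval.
\end{proof}

Regard $A_4$ as the tetrahedral subgroup of $SO(3)$, and let $2A_4$ be its preimage in $SU(2)$. Call a homomorphism $\rho:\pi\to A_4$ \emph{symmetric} if $\rho\circ\phi_*=\rho$ and $\rho(\delta)=1$. It then extends to $\hat\rho:\pi_1(\Nh)\to A_4$ with $\hat\rho(c)=\hat\rho(s)=1$. We define
$$z(Y,\rho)=\langle\, w_1(\Nh)\cup w_2(\hat\rho),\,[\Nh]\,\rangle\in\zz/2,$$
where $w_2(\hat\rho)$ is the obstruction to lifting $\hat\rho$ to $2A_4$. This number depends only on the unoriented bordism class of $(\Nh,\hat\rho)$ over $BA_4$, and the corresponding number vanishes for orientable three-manifolds.

\begin{proposition}
\label{prop:obstruction}
Suppose that $H_1(Y)$ has odd order, and that $\rho$ is symmetric with $z(Y,\rho)=1$. Then $\rho$ does not extend over any compact oriented topological four-manifold $W$ with $\partial W=Y$ and $H^2(W;\zz/2)=0$.
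\end{proposition}
\begin{proof}
Since $H^1(Y;\zz/2)=H^2(Y;\zz/2)=0$, there is a unique lift $\tilde\rho:\pi\to2A_4$. By uniqueness $\tilde\rho\circ\phi_*=\tilde\rho$, so $\tilde\rho$ extends to $\pi_1(N)=\pi_1(T)$ with $\tilde\rho(c)=1$. We have $\tilde\rho(\delta)=\pm1$. If the sign were positive, sending $s$ to $1$ would give a lift of $\hat\rho$, and $z(Y,\rho)$ would be zero. Hence $\tilde\rho(\delta c)=-1$.

Thus $\tilde\rho$ is trivial on one $\rp^3$ summand of $\partial T$, and maps the group of the other onto $\{\pm1\}$. The image of $[\partial T]$ in $H_3(2A_4)$ is zero. Therefore $\tilde\rho_*[Y]$ is, up to sign, the image of $[\rp^3]$ under $\{\pm1\}\hookrightarrow2A_4$. The group $H_3(2A_4)\cong\zz/24$ is generated by the class of $S^3/2A_4$, and the covering $\rp^3\to S^3/2A_4$ has degree $12$. So $\tilde\rho_*[Y]=12\ne0$.

An extension of $\rho$ over $W$ would lift to $2A_4$, and the lift would restrict to $\tilde\rho$. This would give $\tilde\rho_*[Y]=0$.
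\end{proof}

We will compute $z$ by comparison with a manifold of even order homology, using the next lemma. Let $V=H^1(Y;\zz/2)$. We identify $V\oplus V$ with the group of homomorphisms from $\pi$ to the Klein four-group in $A_4$.

\begin{lemma}
\label{lem:form}
Suppose that $\phi$ acts trivially on $V$ and that $\delta$ is zero in $H_1(Y;\zz/2)$. Then every $\psi\in V\oplus V$ is symmetric, and a subgroup of $V\oplus V$ on which $z(Y,\cdot)$ vanishes has order at most $|V|$.
\end{lemma}
\begin{proof}
The first claim is clear. Use $\zz/2$ coefficients, write $w=w_1(\Nh)$, and let $\theta$ be dual to the projective plane along which $N$ was glued. By the hypotheses and the presentation of $\pi_1(\Nh)$,
$$H^1(\Nh)=V\oplus\langle w\rangle\oplus\langle\theta\rangle,$$
where $V$ consists of the classes vanishing on $c$ and $s$. The pullback to the orientation cover $Y\#(S^1\times S^2)$ has kernel $\langle w\rangle$, so it is surjective on $H^1$ by a dimension count. The Gysin sequence then shows that cup product with $w$ is injective on $H^1(\Nh)$. By Poincar\'e duality the symmetric form
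$$B(x,y)=\langle w\cup x\cup y,[\Nh]\rangle$$
is nondegenerate. It is alternating, since $wx^2=\mathrm{Sq}^1(x^2)=0$ by Wu's formula. Restricting to the projective plane gives $B(\theta,x)=x(c)$. So $\theta^\perp=V\oplus\langle\theta\rangle$, and $B$ is nondegenerate on $V\cong\theta^\perp/\langle\theta\rangle$.

For $\psi=(b,b')$ the flat bundle $\hat\psi$ is a sum of line bundles with classes $b$, $b'$ and $b+b'$. Hence $w_2(\hat\psi)=b^2+bb'+b'^2$ and $z(Y,\psi)=B(b,b')$. This is a quadratic form on $V\oplus V$ with nondegenerate polarisation, so it cannot vanish on a subspace of more than half the dimension.
\end{proof}

\section{Double branched covers of symmetric links}
\label{sec:circles}

Let $\iota$ be the involution $x\mapsto-x$ of $S^3=\rr^3\cup\{\infty\}$. A link is \emph{symmetric} if it is $\iota$-invariant and misses $0$ and $\infty$. It is then the preimage of a link in $\rp^2\times\rr$, and we call it \emph{odd} if that link is nonzero in $H_1(\rp^2\times\rr;\zz/2)$. We draw diagrams on the unit sphere, viewed from $\infty$.

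Given a chessboard colouring, say that a crossing has type $+1$ if the overstrand sweeps through the black regions when turned anticlockwise, and type $-1$ otherwise. A diagram whose crossings all have the same type is alternating. A generic path between antipodal points meets a symmetric diagram of an odd link an odd number of times. So the antipodal map exchanges the colours. It also reverses the orientation of the sphere, and hence \emph{preserves the types of crossings}.

For any link $L$, let $O(L)$ be the quotient of $\pi_1(S^3\setminus L)$ by the squares of the meridians. Then $\pi_1(\Sigma(L))$ is the subgroup of products of evenly many meridians. Conjugation by a meridian is induced by the covering involution $\tau$, and acts by $-1$ on $H_1(\Sigma(L))$. If $L$ is symmetric with nonzero determinant, $\iota$ has two lifts to $\Sigma(L)$, which differ by $\tau$. Each has Lefschetz number two, and its fixed points lie over $\{0,\infty\}$ and have index one. So both lifts are involutions as in Section \ref{sec:inv}: one fixes the two preimages of $0$, and the other fixes those of $\infty$. Once a lift $\phi$ is chosen, we base $\pi_1(\Sigma(L))$ at one of its fixed points $p$, and $O(L)$ at the image of $p$.

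Consider the seven great circles cut out by the planes
$$x_3=x_1\cos(2\pi i/7)+x_2\sin(2\pi i/7),\qquad i=0,\dots,6.$$
Giving all crossings type $+1$ produces an odd symmetric alternating link $L_7$. Each of its components is preserved by $\iota$. Let $Y_7=\Sigma(L_7)$ and $G=\pi_1(Y_7,p)$.

\begin{lemma}
\label{lem:seven}
The following hold for either lift $\phi$.
\begin{enumerate}
\item $\Hom(G,\zz/3)=0$.
\item $D=\Hom(G,\zz/4)$ is isomorphic to $(\zz/4)^6$. The action of $\phi$ on $D$ is $1+2\alpha$, where $\alpha$ is an endomorphism of $V=D/2D=H^1(Y_7;\zz/2)$ with no invariant subspace of dimension one or two.
\item $\delta$ is zero in $H_1(Y_7;\zz/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be $\zz/3$ or $\zz/4$. A Dehn colouring assigns an element of $A$ to each region of the diagram. It gives each edge the sum of the two adjacent values, and at each crossing the two edges of the overstrand must receive the same sum. These sums form a Fox colouring, and sending a product of two meridians to the difference of their colours defines an element of $\Hom(G,A)$. This identifies $\Hom(G,A)$ with the Dehn colourings that vanish on the two polar regions, which have opposite chessboard colours. The lift fixing the preimages of $\infty$ acts on colourings by the antipodal map, and the other lift acts by its negative.

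Number the strands $1,\dots,7$ from north to south at each longitude. Strands $j$ and $j+1$ cross at the longitudes $\pi m/7$ with $m\equiv j\pmod 2$. Between them lies a ring of seven regions, centred at the longitudes $\pi m/7$ with $m\equiv j+1\pmod2$. Label the region by $(j,i)$, where $i=m\bmod 7$. The antipodal map sends region $(j,i)$ to region $(7-j,i)$.

Record the values on ring $j$ as an element $h_j\in A[\sigma]/(\sigma^7-1)$, with the value on $(j,i)$ as the coefficient of $\sigma^i$. Put $h_0=h_7=0$ for the polar regions. At a crossing, the southern value minus the northern value is plus or minus the western value minus the eastern value. The sign alternates with $j$ because the diagram is alternating. After replacing $\sigma$ by $\sigma^{-1}$ if necessary, the colouring conditions are
$$h_{j+1}-h_{j-1}=(-1)^jd\,h_j\quad(1\le j\le6),\qquad d=\sigma-\sigma^{-1}.$$
Solving in terms of $h_1$ gives
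$$h_6=(-3d+4d^3-d^5)\,h_1,\qquad h_7=(1-6d^2+5d^4-d^6)\,h_1.$$
Let $\nu=1+\sigma+\dots+\sigma^6$. Expanding, we find
\begin{align}
1-6d^2+5d^4-d^6&=-\nu+4\bigl(16-10(\sigma^2+\sigma^5)+3(\sigma^3+\sigma^4)\bigr),\label{eq:h7}\\
-3d+4d^3-d^5&\equiv1+2v-\nu\pmod 4,\qquad v=\sigma^2+\sigma^3+\sigma^6.\label{eq:h6}
\end{align}

In characteristic three, \eqref{eq:h7} takes the value $1$ at $\sigma=1$ and the nonzero value $-(\sigma+\sigma^{-1})^2$ at a primitive seventh root of unity. So it is a unit modulo $3$, and (1) follows.

Modulo $4$ the condition $h_7=0$ becomes $\nu h_1=0$. Thus $D$ is the augmentation ideal, which is free of rank six. The antipodal map replaces $h_1$ by $h_6$, so by \eqref{eq:h6} it acts on $D$ by $1+2v$. Its negative is $1+2(v+1)$. Hence $\alpha$ is multiplication by $v$ or by $v+1$. Modulo $2$ we have $v^8=v$ and $v^2+v=\sigma^2(1+\sigma)^3$, and the latter is invertible on the augmentation ideal. So $\alpha$ is annihilated by $(x^8+x)/(x^2+x)$, a product of two irreducible cubics. Every $\alpha$-invariant subspace therefore has dimension divisible by three, which proves (2).

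For (3), take $\beta$ to be the lift of a meridian loop $m$, so that $\delta=m\,\iota_*(m)^{-1}$. Since $\iota$ preserves each component, $\iota_*(m)=gmg^{-1}$ for some $g\in O(L_7)$. Replacing $g$ by $gm$ if necessary, we may assume $g\in G$. Then $\delta=(mgm)g^{-1}$ has homology class $-2[g]$.
\end{proof}

\section{Using long twists}
\label{sec:twists}

In this section we construct the knots, and find a condition on the representations that extend over a homotopy ribbon ball.

Tie a trefoil into $L_7$ inside a small ball, and tie its image under $\iota$ in the antipodal ball. This gives an odd symmetric link $L_0$ with
$$Y_0=\Sigma(L_0)=Y_7\#L(3,1)\#-\!L(3,1).$$
For either lift $\phi$ we have
$$\pi_1(Y_0,p)=G*\langle a\rangle*\langle a'\rangle,\qquad a^3=a'^3=1,$$
where $a$ comes from the first ball, $a'=\phi_*(a)$, and $\phi_*$ preserves $G$. Choose meridians $m_0,\dots,m_6\in O(L_0)$ of the seven components, represented by loops that miss the two balls. We use two families of \emph{test elements} of $\pi_1(Y_0)$:
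\begin{itemize}
\item $u_i=m_0\cdot am_ia^{-1}$ for $i=1,\dots,6$, formed using one of the two lifts;
\item $t_g=m_0\cdot xm_0x^{-1}$ with $x=aga^{-1}$, formed using each of the two lifts, where $g$ runs over a finite subset of $G$ that maps onto $H_1(Y_7;\zz/4)$.
\end{itemize}
By Lemma \ref{lem:seven}(1), the class of $u_i$ in $H_1(Y_0;\zz/3)$ is $-2[a]=[a]$.

Each test element is a product of two meridians. So it is freely homotopic to the preimage in $Y_0$ of an arc with endpoints on $L_0$. By general position we may assume that these arcs project to disjoint embedded arcs in $\rp^2\times\rr$. An isotopy of $\rp^2\times\rr$ shrinks each one to a short segment in the $\rr$ direction. Lifting the isotopy, we obtain a symmetric diagram $\cald$ of $L_0$ in which each of these arcs is the crossing arc of its own crossing. Fix $\cald$, and list its crossings as $e_1,\dots,e_r$ and their antipodes. We arrange that the test elements belong to crossings among $e_1,\dots,e_r$. Call the six crossings belonging to the $u_i$ \emph{special}. Let $\gamma_j\subset Y_0$ be the preimage of the crossing arc of $e_j$. The antipodal crossing gives the curve $\phi\gamma_j$, for either lift $\phi$.

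Choose positive integers $n_1,\dots,n_r$ such that
\begin{equation}
\label{eq:cong}
n_j\equiv3\pmod6\ \text{ if $e_j$ is special},\qquad n_j\equiv0\pmod{12}\ \text{ otherwise}.
\end{equation}
If $e_j$ has type $\epsilon$, add $n_j$ half twists there, so that $e_j$ is replaced by a row of $n_j+\epsilon$ crossings of type $+1$. Make the antipodal replacement at the antipodal crossing. Call the resulting symmetric link $K$, and let $Y=\Sigma(K)$.

\begin{lemma}
\label{lem:knot}
$K$ is an alternating knot, and its determinant tends to infinity with the $n_j$.
\end{lemma}
\begin{proof}
The antipodal map preserves types, so all crossings have type $+1$. In $\rp^2\times\rr$ the link $L_0$ has seven components. An even number of half twists does not change how the strands are connected. An odd number, added at a crossing between distinct components, merges those components. The special crossings join component $0$ to each of the other six. So the image of $K$ is a knot. It is nonzero in $H_1(\rp^2\times\rr;\zz/2)$, so its preimage $K$ is connected.

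A special crossing lies between distinct components of $L_0$, so its edge in the Tait graph of $\cald$ is neither a loop nor a bridge. That edge is replaced by at least $n_j-1$ edges in series or in parallel. The number of spanning trees, which equals the determinant, is therefore at least $n_j-1$.
\end{proof}

Let $X\subset Y_0$ be the exterior of all the curves $\gamma_j$ and $\phi\gamma_j$. By the Montesinos trick, $Y$ is obtained from $X$ by Dehn filling along the slopes $\mu_j+n_j\lambda_j$ and their images under $\phi$. Here $\mu_j$ is a meridian of $\gamma_j$ and $\lambda_j$ is a longitude. The involutions of $Y_0$ and $Y$ agree on $X$.

Let $R=\zz[\omega]/4$, where $\omega$ is a primitive cube root of unity. Let $C_3=\langle\omega\rangle$, and let
$$\Gamma=R\rtimes C_3,\qquad (y,\eta)(y',\eta')=(y+\eta y',\eta\eta').$$
Elements of $\Gamma$ outside $R$ have order three, and elements of $R$ have order dividing four. The subgroup $2R\rtimes C_3$ is isomorphic to $A_4$. Call $\rho:\pi_1(X)\to\Gamma$ \emph{admissible} if it kills each $\mu_j$ and $\lambda_j^{n_j}$, and their images under $\phi$. An admissible homomorphism factors through both $\pi_1(Y_0)$ and $\pi_1(Y)$, and we use the same letter for all three.

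\begin{lemma}
\label{lem:adm}
Every homomorphism $\chi$ from $\pi_1(Y_0)$ or $\pi_1(Y)$ to $C_3$ is admissible. If $\chi(a)$ and $\chi(a')$ are both nontrivial, then so is every lift of $\chi$ to a homomorphism from $\pi_1(Y_0)$ or $\pi_1(Y)$ to $\Gamma$.
\end{lemma}
\begin{proof}
In each case it is enough to check that $\lambda_j^{n_j}$ and its image under $\phi$ are killed. For $\chi$ this holds because $3$ divides $n_j$. For a lift it holds at the nonspecial crossings because $\Gamma$ has exponent $12$. At a special crossing $\chi$ is nontrivial on both $\lambda_j$ and $\phi\lambda_j$, so their images in $\Gamma$ have order three.
\end{proof}

We next describe a cobordism relating $Y_0$ and $Y$. Let $M_j$ be the lens space given by $\pm n_j$ surgery on an unknot, and let $\kappa_j\subset M_j$ be a meridian of that unknot. Glue $M_j\times[0,1]$ to $Y_0\times[0,1]$ by identifying solid torus neighbourhoods of $\kappa_j\times\{1\}$ and $\gamma_j\times\{1\}$, matching the Seifert longitude of $\kappa_j$ with $\lambda_j$. The exterior of $\kappa_j$ is a solid torus. For the appropriate sign, its meridian is glued to $\mu_j+n_j\lambda_j$. Since $\phi$ reverses orientation, the same construction at $\phi\gamma_j$ uses $-M_j$. Doing this for all $j$ gives an oriented cobordism
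\begin{equation}
\label{eq:Z}
Z:\quad Y_0\sqcup\bigsqcup_{j=1}^r(M_j\sqcup-M_j)\ \longrightarrow\ Y,
\end{equation}
with $2r$ one-handles and $2r$ two-handles. Any admissible $\rho$ extends over $Z$. The extension sends the generators of $\pi_1(M_j)$ and $\pi_1(-M_j)$ to $\rho(\gamma_j)$ and $\rho(\phi\gamma_j)$, up to conjugacy.

\begin{proposition}
\label{prop:orders}
There is a constant $C$, depending only on $\cald$, with the following property. Suppose that
\begin{equation}
\label{eq:growth}
n_j>21\,(C+n_1+\dots+n_{j-1})\qquad\text{for all }j.
\end{equation}
If an admissible $\rho$ extends over a homotopy ribbon rational ball bounded by $Y$, then $\rho(\gamma_j)$ and $\rho(\phi\gamma_j)$ have the same order for every $j$.
\end{proposition}
\begin{proof}
Let $M$ be a closed oriented three-manifold with a homomorphism $\rho$ to $\Gamma$. Some number $k\ge1$ of copies of $(M,\rho)$ bound a four-manifold $U$ over $B\Gamma$. Let $\widetilde U$ be the associated $\Gamma$-cover. The signature defect is
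$$\Delta(M,\rho)=\frac1k\left(\frac{\sign\widetilde U}{|\Gamma|}-\sign U\right).$$
It is independent of the choice of $U$, even among topological manifolds, because signature is multiplicative in finite covers of closed manifolds. Below, $O(1)$ denotes a quantity bounded in terms of $\cald$ alone.

Suppose that $\rho$ extends over a homotopy ribbon ball $W$, and that $\pi_1(X)$ has $q$ generators. Then so does $\pi_1(W)$, which gives $b_1(\widetilde W)\le q|\Gamma|$. The pair $(W,Y)$ is $1$-connected, so $b_3(\widetilde W)=b_1(\widetilde W,\partial\widetilde W)=0$. The Euler characteristic of $\widetilde W$ is $|\Gamma|$, and hence $b_2(\widetilde W)\le(q+1)|\Gamma|$. Thus $\Delta(Y,\rho)=O(1)$. There are finitely many homomorphisms $\pi_1(Y_0)\to\Gamma$, so $\Delta(Y_0,\rho)=O(1)$. The cobordism $Z$ has $2r$ two-handles, so it and its $\Gamma$-cover have signature $O(1)$.

Now consider a homomorphism on $\pi_1(L(n,1))$ whose image has order $o$. The associated $o$-fold cover extends to a cover of the disk bundle of Euler number $\pm n$, branched along the zero section. The $G$-signature theorem (see \cite{cg}) shows that the defect is
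$$\pm\left(\frac n3\Bigl(1-\frac1{o^2}\Bigr)-\Bigl(1-\frac1o\Bigr)\right),$$
with a sign that depends only on the orientation. Let $o_j$ and $o_j'$ be the orders of $\rho(\gamma_j)$ and $\rho(\phi\gamma_j)$. Adding up the defects over the boundary of \eqref{eq:Z} gives
$$\Bigl|\sum_{j=1}^r\pm\, n_j\bigl(o_j^{-2}-o_j'^{\,-2}\bigr)\Bigr|\le C$$
for a constant $C$ depending only on $\cald$. All orders are at most four. So each difference $o_j^{-2}-o_j'^{\,-2}$ has absolute value at most $1$, and if nonzero, at least $\frac19-\frac1{16}>\frac1{21}$. If some difference is nonzero, then by \eqref{eq:growth} the last such term exceeds $C$ plus the sum of the absolute values of the earlier terms. This is a contradiction.
\end{proof}

The same cobordism transfers the invariant $z$ from $Y_7$ to $Y$. Fix a lift $\phi$. For $\psi\in\Hom(G,2R)\cong V\oplus V$, define $\rho_\psi:\pi_1(Y_0)\to2R\rtimes C_3\cong A_4$ by
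$$\rho_\psi(g)=(\psi(g),1)\quad(g\in G),\qquad\rho_\psi(a)=\rho_\psi(a')=(0,\omega).$$
It is admissible by Lemma \ref{lem:adm}.

\begin{lemma}
\label{lem:z}
The homomorphism $\rho_\psi$ is symmetric on $Y$, and $z(Y,\rho_\psi)=z(Y_7,\psi)$.
\end{lemma}
\begin{proof}
Choose the path $\beta$ in $X$, away from the two lens space summands of $Y_0$. By Lemma \ref{lem:seven}(2) and (3), $\rho_\psi$ is $\phi$-invariant on $\pi_1(Y_0)$ and kills $\delta$. The same is then true on $\pi_1(X)$, and so on $\pi_1(Y)$.

Let $\Nh_7$, $\Nh_0$ and $\Nh$ be the closed nonorientable manifolds associated to $Y_7$, $Y_0$ and $Y$. Then $\Nh_0=\Nh_7\#L(3,1)$. Gluing each $M_j\times[0,1]$ to $\Nh_0\times[0,1]$ along the image of $\gamma_j$ gives a bordism over $BA_4$ from $\Nh_0\sqcup\bigsqcup M_j$ to $\Nh$. So $\Nh$ is bordant over $BA_4$ to the disjoint union of $\Nh_7$ and some orientable manifolds. The latter contribute nothing to $z$.
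\end{proof}

\section{Homotopy ribbon rational balls}
\label{sec:proof}

We now prove Theorem \ref{thm:main}. Choose the $n_j$ to satisfy \eqref{eq:cong} and \eqref{eq:growth}. By Lemma \ref{lem:knot} this gives infinitely many alternating knots $K$, and Lemma \ref{lem:ball} gives parts (1) and (2). For part (3), suppose that $Y=\Sigma(K)$ bounds a homotopy ribbon rational ball $W$.

Since $H_1(W,Y)=0$, the finite group $H_2(W)\cong H^2(W,Y)$ is zero. The exact sequence of the pair then gives $|H_1(Y)|=|H_1(W)|^2$. This number is odd because $K$ is a knot, so
\begin{equation}
\label{eq:H2}
H^2(W;\zz/2)=0.
\end{equation}
It is divisible by three by Lemma \ref{lem:adm}, so there is a nontrivial homomorphism $\chi:\pi_1(W)\to C_3$. Its restriction to $Y$ is nontrivial and admissible. As a homomorphism on $\pi_1(Y_0)$ it is trivial on $G$, by Lemma \ref{lem:seven}(1). Applying Proposition \ref{prop:orders} at a special crossing shows that $\chi(a)$ and $\chi(a')$ have the same order. So both are nontrivial, and $\chi\circ\phi_*=\chi^{\pm1}$. The two lifts of $\iota$ act on homology with opposite signs, and we now fix $\phi$ to be the one that preserves $\chi$. Inverting $\chi$ if necessary, we have
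$$\chi(a)=\chi(a')=\omega.$$

Let $R_\chi$ denote $R$ with the action given by $\chi$. Classes in $H^1(\,\cdot\,;R_\chi)$ are lifts of $\chi$ to $\Gamma$, up to conjugation by $R$. By Lemma \ref{lem:adm}, the groups $H^1(Y;R_\chi)$ and $H^1(Y_0;R_\chi)$ are the same submodule of $H^1(X;R_\chi)$. As $\omega-1$ is a unit in $R$, each class has a unique representative of the form
\begin{equation}
\label{eq:rho}
\rho(g)=(\psi(g),1)\quad(g\in G),\qquad\rho(a)=(0,\omega),\qquad\rho(a')=(t,\omega).
\end{equation}
Thus
$$H^1(Y;R_\chi)\cong\Hom(G,R)\oplus R,$$
which has order $16^7$ by Lemma \ref{lem:seven}(2). The restriction map from $H^1(W;R_\chi)$ is injective because $W$ is homotopy ribbon. Let $S$ be its image. This is the $R$-submodule of pairs $(\psi,t)$ for which \eqref{eq:rho} extends over $W$.

\begin{lemma}
\label{lem:count}
$|S|\ge16^3$.
\end{lemma}
\begin{proof}
Let $h^i$ be the order of $H^i(W;R_\chi)$. We have $h^0=1$ because $\omega-1$ is a unit. We have $h^3=h^4=1$ by duality, because $(W,Y)$ is $1$-connected. The Euler characteristic of $W$ is one, so $h^2=16h^1$.

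The $C_3$-module $R$ is the complement of the trivial summand in $(\zz/4)[C_3]$, so it is isomorphic to its Pontryagin dual. Hence $H^2(W,Y;R_\chi)\cong H_2(W;R_\chi)$ has order $h^2$. The exact sequence
$$H^1(W;R_\chi)\to H^1(Y;R_\chi)\to H^2(W,Y;R_\chi)$$
gives $16^7\le h^1h^2=16(h^1)^2$. Finally $|S|=h^1$.
\end{proof}

\begin{lemma}
\label{lem:two}
If $(\psi,t)\in S$, then $\psi$ takes values in $2R$.
\end{lemma}
\begin{proof}
Let $S'$ be the projection of $S$ to $\Hom(G,R)=D\oplus\omega D$. We first show that the kernel of each $\psi\in S'$ is $\phi$-invariant. Let $\rho$ be as in \eqref{eq:rho}, and consider a test element $t_g=(m_0xm_0)\,x^{-1}$, where $x=aga^{-1}$. Conjugation by $m_0$ preserves $G$ and acts by $-1$ on homology. So $\rho(x)=(\omega\psi(g),1)$ and $\rho(m_0xm_0)=(-\omega^{-1}\psi(g),1)$. Since $-\omega^{-1}-\omega=1$, we obtain $\rho(t_g)=(\psi(g),1)$. Since $\chi\circ\phi_*=\chi$, the same calculation gives $\rho(\phi_*t_g)=(\psi(\phi_*g),1)$. By Proposition \ref{prop:orders}, $\psi(g)=0$ if and only if $\psi(\phi_*g)=0$. The test elements cover every class in $H_1(Y_7;\zz/4)$, so the claim follows.

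Write $\psi=\psi_1+\omega\psi_2$ with $\psi_1,\psi_2\in D$. The subgroup $P=\langle\psi_1,\psi_2\rangle$ of $D$ is the annihilator of $\ker\psi$, so it is also $\phi$-invariant. Let $\overline P$ be its image in $V$, and write $P\cap2D=2Q$ for a subspace $Q\subset V$. As $P$ has two generators, $\dim Q\le2$. As $P$ is invariant under $1+2\alpha$,
\begin{equation}
\label{eq:PQ}
\overline P+\alpha\overline P\subset Q.
\end{equation}

Suppose now that some $\psi\in S'$ does not take values in $2R$, so that $\overline P\ne0$. By Lemma \ref{lem:seven}(2) and \eqref{eq:PQ}, $\overline P$ is a line $\langle b\rangle$ and $Q=\langle b,\alpha b\rangle$. After multiplying $\psi$ by a power of $\omega$, we may assume that $\psi_1$ reduces to $b$ and that $\psi_2=2y$ with $y\in V$. Then $Q=\langle b,y\rangle$, so
\begin{equation}
\label{eq:y}
y\equiv\alpha b\pmod{\langle b\rangle}.
\end{equation}
Let $2\eta_1+2\omega\eta_2$ be any element of $S'$ killed by two, where $\eta_1,\eta_2\in V$. Adding it to $\psi$ does not change $b$, and replaces $y$ by $y+\eta_2$. Since \eqref{eq:y} also holds for the sum, $\eta_2\in\langle b\rangle$. The same argument, applied to $\omega$ times this element, gives $\eta_1+\eta_2\in\langle b\rangle$. So at most four elements of $S'$ are killed by two. Therefore $|S'|\le16$ and $|S|\le16^2$, contradicting Lemma \ref{lem:count}.
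\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $E=\{\psi\,:\,(\psi,0)\in S\}$. By Lemma \ref{lem:two} this is a subgroup of $\Hom(G,2R)\cong V\oplus V$. By Lemma \ref{lem:count},
$$|E|\ge|S|/|R|\ge256>64=|V|.$$
Lemma \ref{lem:seven} shows that $Y_7$ satisfies the hypotheses of Lemma \ref{lem:form}. So there is some $\psi\in E$ with $z(Y_7,\psi)=1$. By Lemma \ref{lem:z}, $\rho_\psi$ is symmetric on $Y$ and $z(Y,\rho_\psi)=1$.

Since $(\psi,0)\in S$, the homomorphism $\rho_\psi$ extends to $\pi_1(W)\to\Gamma$. The extension takes values in $A_4$, because $\pi_1(Y)\to\pi_1(W)$ is surjective. In view of \eqref{eq:H2}, this contradicts Proposition \ref{prop:obstruction}.
\end{proof}

\section{Open questions}
\label{sec:questions}

The examples leave several questions unanswered.
\begin{itemize}
\item Does the conjecture become true if ribbon cobordisms are replaced by the quasi-ribbon cobordisms of \cite{go}? Any punctured rational ball is a quasi-ribbon cobordism from $S^3$, so this would include Conjecture 2 of \cite{go}.
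\item If $L$ is alternating and $\Sigma(L)$ bounds a rational ball, does $\Sigma(L)\#\rp^3\#\rp^3$ always bound a ribbon one?
\item Do the manifolds $\Sigma(K)$ of Theorem \ref{thm:main} bound $\zz/2$-homology balls?
\item Our knots have a very large number of crossings. What is the smallest counterexample?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{agl} P.~Aceto, M.~Golla and A.~G.~Lecuona, \emph{Handle decompositions of rational homology balls and Casson--Gordon invariants}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem{brejevs} V.~Brejevs, \emph{On slice alternating 3-braid closures}, arXiv:2012.00577.

\bibitem{cg} A.~J.~Casson and C.~McA.~Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. 32, Part 2, Amer. Math. Soc. (1978).

\bibitem{csssz} E.~Choi, N.~Saglam, J.~Simone, K.~Stuopis and H.~Zhou, \emph{Cubiquitous lattices and branched covers bounding rational balls}, arXiv:2405.00500.

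\bibitem{dlvw} A.~Daemi, T.~Lidman, D.~S.~Vela-Vick and C.-M.~M.~Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022), 108580.

\bibitem{do} A.~Donald and B.~Owens, \emph{Concordance groups of links}, Algebr. Geom. Topol. 12 (2012).

\bibitem{gilmer} P.~M.~Gilmer, \emph{On the slice genus of knots}, Invent. Math. 66 (1982).

\bibitem{gj} J.~E.~Greene and S.~Jabuka, \emph{The slice-ribbon conjecture for 3-stranded pretzel knots}, Amer. J. Math. 133 (2011).

\bibitem{go} J.~E.~Greene and B.~Owens, \emph{Alternating links, rational balls, and cube tilings}, arXiv:2212.06248.

\bibitem{kawauchi} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. 25 (2009).

\bibitem{lisca} P.~Lisca, \emph{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. 11 (2007).

\bibitem{pp} J.~Park and M.~Powell, \emph{A ribbon obstruction and derivatives of knots}, Israel J. Math. 250 (2022).

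\bibitem{simone} J.~Simone, \emph{Classification of torus bundles that bound rational homology circles}, Algebr. Geom. Topol. 23 (2023).

\end{thebibliography}

\end{document}
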